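# The sharp bound 2n/7 for odd induced subgraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-vertex graph without isolated vertices has an induced subgraph on at least $2n/7$ vertices in which all degrees are odd. This matches Caro's upper bound of 1994 and determines the extremal function exactly for every $n$. The best previous lower bound was about $n/5$. The same bound $2n/7$ holds when the parity of the degree is prescribed arbitrarily at each vertex, where the best previous bound was $2n/11$. The proof is self-contained and gives a deterministic polynomial-time algorithm.

## 1. Introduction

Let $G=(V,E)$ be a finite simple graph on $n$ vertices. For $S\subseteq V$ and $v\in V$, write $d_S(v)=|N(v)\cap S|$. Given a labelling $\ell:V\to\mathbb F_2$, call $S$ **$\ell$-admissible** if
$$d_S(v)\equiv \ell(v)\pmod 2\qquad\text{for every }v\in S.$$
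Let $h_\ell(G)$ be the largest size of an $\ell$-admissible set, and put
$$f_{\rm o}(G)=h_{\mathbf 1}(G),\qquad f_{\rm oe}(G)=\min_\ell h_\ell(G).$$
Thus $f_{\rm o}(G)$ is the largest order of an induced subgraph with all degrees odd. Let $c_{\rm o}$ and $c_{\rm oe}$ be the infima of $f_{\rm o}(G)/n$ and $f_{\rm oe}(G)/n$ over all graphs without isolated vertices.

### Previous results

Gallai proved that the vertex set of every graph can be split into two sets, each inducing a subgraph with all degrees even [9, Problem 5.17]. Hence $h_{\mathbf 0}(G)\ge n/2$, which is sharp.

The odd case is harder. For graphs without isolated vertices, Caro [4] proved $f_{\rm o}(G)=\Omega(\sqrt n)$ and Scott [10] proved $f_{\rm o}(G)=\Omega(n/\log n)$. Ferber and Krivelevich [5] settled the folklore conjecture that $c_{\rm o}>0$ by showing $c_{\rm o}\ge 10^{-4}$. Gutin, Hao and Zhou [7] obtained $c_{\rm o}\ge 2/21$. Zeng [12] obtained $c_{\rm o}\ge 1/5$, and remarked that his argument allows a marginal further improvement.

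In the other direction, Caro [4] observed that the complement of the 7-cycle gives $c_{\rm o}\le 2/7$. Ai, Guo, Gutin, Hao and Yeo [1] proved $f_{\rm o}(G)\ge 2n/7$ when the maximum degree is at most four.

Prescribed parities were introduced by Gutin and Yeo [8]. The successive lower bounds on $c_{\rm oe}$ were $1/10004$ [2], $2/21$ [7] and $2/11$ [6]. Gutin, Hao and Zhou [7] asked whether $c_{\rm o}=2/7$, and how much smaller $c_{\rm oe}$ can be.

### New results

We answer both questions: $c_{\rm o}=c_{\rm oe}=2/7$.

**Theorem 1.** *Let $G$ be an $n$-vertex graph without isolated vertices. For every labelling $\ell$,*
$$h_\ell(G)\ge \frac{2n}{7}.$$
*An $\ell$-admissible set of at least this size can be found in deterministic polynomial time.*

**Corollary 2.** *For every $n\ge2$, with minima taken over $n$-vertex graphs without isolated vertices,*
$$\min_G f_{\rm o}(G)=2\left\lceil \frac n7\right\rceil,\qquad \min_G f_{\rm oe}(G)=\left\lceil \frac{2n}7\right\rceil .$$

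Scott [10] conjectured that $f_{\rm o}(G)\ge n/\chi(G)$ for graphs without isolated vertices. This is false for $\chi=2$, as shown by Wang and Wu [11], and true for $\chi\ge5$ by [12]. Theorem 1 proves it for $\chi=4$, leaving only $\chi=3$. It also improves the bound $65n/256$ for bipartite graphs from [6].

Theorem 1 comes from an inequality relating two labellings. Define the **dual labelling** by
$$\ell^*(v)=\ell(v)+\deg_G(v)\pmod 2,$$
so that $\ell^{**}=\ell$. Call $P\subseteq V$ an **obstruction** for $\ell$ if

- every vertex outside $P$ has an even number of neighbours in $P$, and
- $\sum_{v\in P}\ell(v)=1$ in $\mathbb F_2$.

**Theorem 3.** *Let $k\ge2$ be an integer, and suppose that every obstruction for $\ell$ has at least $k$ vertices. Then*
$$(3k-1)\,h_\ell(G)\ \ge\ (k-1)\,n+h_{\ell^*}(G), \tag{1}$$
*and*
$$h_\ell(G)\ \ge\ \frac{k-1}{3k-2}\,n. \tag{2}$$

An obstruction of size one is an isolated vertex, and obstructions of size two can be removed by induction. So Theorem 1 reduces to the case $k=3$, where (1) reads $8h_\ell\ge 2n+h_{\ell^*}$. Caro's example attains equality in this inequality.

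### Outline and sources

For $R\subseteq V$, let $B(R)$ be the set of vertices outside $R$ whose number of neighbours in $R$ has the prescribed parity. We attach to $R$ an affine space of subsets of $R\cup B(R)$, and call a vertex *dead* if it lies in none of them. We prove three facts.

1. Always $2h_\ell\ge |B(R)|$.
2. If no vertex of $R$ is dead, then $3h_\ell\ge |R|+|B(R)|$.
3. If a vertex of $R$ is dead, then under the hypothesis of Theorem 3 we can shrink $R$ without decreasing $k|B(R)|+(k-1)|R|$.

Starting from the complement of a largest $\ell^*$-admissible set then gives (1).

The first fact is due to Guo, Gutin, Hao, Shi, Zhang and Zhou [6], who built on Zeng's odd cuts [12]. The second uses two ideas that appear in the work of Ai, Guo, Gutin and Zhou [3] on odd subgraphs with many edges. They construct a random even induced subgraph on which every nonzero linear form equals $1$ with probability between $1/3$ and $2/3$; our Lemma 5 is an abstract, dual form of that statement. They also lift even sets to odd sets using equations of the form (4) below, in the case where the block indexed by $R$ is invertible.

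The new ingredients are the treatment of dead vertices (Lemmas 8–10) and the use of the dual labelling. We prove everything that we use.

## 2. Two lemmas over $\mathbb F_2$

All vectors and matrices are over $\mathbb F_2$. We identify a set with its indicator vector. We write $|x|$ for the weight (the number of ones) of $x$, and $e_v$ for a standard basis vector. The first lemma is standard.

**Lemma 4.**

(a) *Let $M$ be a symmetric matrix with diagonal vector $a$. Then $p^{\mathsf T}Mp=p^{\mathsf T}a$ for all $p$, and $a$ lies in the column space of $M$.*

(b) *Let $L$ be a subspace of $\mathbb F_2^C$. Every coset of $L$ contains a vector of weight at least $\dim L$. If no coordinate vanishes identically on $L$, then every coset contains a vector of weight at least $(|C|+\dim L)/3$.*

*Proof.* (a) The off-diagonal terms of $p^{\mathsf T}Mp$ cancel in pairs, and $p_i^2=p_i$. This gives the identity. Hence $a$ is orthogonal to $\ker M$. Since $M$ is symmetric, $(\ker M)^\perp$ is its column space.

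(b) Let $w$ be the largest weight in a given coset. There is a set of $\dim L$ coordinates onto which $L$ projects bijectively. Some vector of the coset equals $1$ on all of them, so $w\ge\dim L$. If no coordinate vanishes on $L$, each coordinate equals $1$ on exactly half of the coset, so $2w\ge|C|$. Adding the two inequalities gives $3w\ge |C|+\dim L$. ∎

**Lemma 5.** *Let $X$ be a nonempty finite affine space over $\mathbb F_2$, and let $I$ be a finite set. For each $i\in I$, let $g_{i,0},g_{i,1},g_{i,2}:X\to\mathbb F_2$ be affine functions. Suppose that*

(i) *$g_{i,0}+g_{i,1}+g_{i,2}$ is identically $1$ for each $i\in I$;*

(ii) *for every map $\sigma:I\to\{0,1,2\}$, the functions $g_{i,\sigma(i)}$, $i\in I$, have a common zero in $X$.*

*Call $x\in X$ **feasible** if, for each $i\in I$, at least one of $g_{i,0},g_{i,1},g_{i,2}$ vanishes at $x$.*

*Let $f_1,\dots,f_m$ be a list of affine functions on $X$, with repetitions allowed, none of which is identically zero. Then there is a feasible $x$ such that $f_j(x)=1$ for at least $m/3$ indices $j$.*

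*Proof.* We use induction on $|I|+m$. If $I=\emptyset$, every point is feasible. Each $f_j$ equals $1$ on at least half of $X$, so averaging gives the result.

Otherwise fix $i\in I$. By (i), exactly one of $g_{i,0},g_{i,1},g_{i,2}$ equals $1$ at each feasible point. These three functions are distinct: if two were equal, the third would be identically $1$, contrary to (ii).

Suppose that all three occur in the list. Delete one copy of each and apply induction. We get a feasible point at which at least $(m-3)/3$ of the remaining functions equal $1$. One of the three deleted functions also equals $1$ there, as required.

Suppose instead that one of them, say $g$, does not occur in the list. Let $X'=\{x\in X:g(x)=0\}$, which is nonempty by (ii). The only affine functions on $X$ that vanish on all of $X'$ are $0$ and $g$. So no $f_j$ vanishes identically on $X'$. Conditions (i) and (ii) hold on $X'$ for the index set $I\setminus\{i\}$. The point of $X'$ given by induction is also feasible at $i$, because $g$ vanishes there. ∎

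## 3. The affine space attached to a vertex set

Throughout this section, fix $G$, $\ell$ and a set $R\subseteq V$. Put
$$B=B(R)=\{v\in V\setminus R:\ d_R(v)\equiv\ell(v)\pmod 2\},\qquad W=R\cup B.$$
Vectors are indexed by $W$, and we regard $\ell$ as such a vector by restriction. Let $A$ be the adjacency matrix of $G[W]$, and let $y$ be the indicator vector of $R$. Define
$$a=Ay+\ell,\qquad M=A+\operatorname{Diag}(a).$$
By the definition of $B$, the vector $a$ vanishes on $B$. Hence $\operatorname{Diag}(a)\,y=a$, and so
$$My=\ell. \tag{3}$$
Let
$$X=\{x\in\mathbb F_2^W:\ (Mx)_r=a_r+\ell_r\ \text{ for all }r\in R\}, \tag{4}$$
and let
$$K=\{z\in\mathbb F_2^W:\ (Mz)_r=0\ \text{ for all }r\in R\}$$
be the corresponding linear space. For $v\in B$, define three affine functions on $X$:
$$g_{v,0}(x)=(Ax)_v+\ell_v,\qquad g_{v,1}(x)=(Ax)_v+\ell_v+x_v+1,\qquad g_{v,2}(x)=x_v .$$

**Lemma 6.** *The space $X$ is nonempty, and these functions satisfy conditions (i) and (ii) of Lemma 5 with $I=B$. Every feasible point is an $\ell$-admissible set of $G$.*

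*Proof.* Condition (i) is immediate. For (ii), let $\sigma:B\to\{0,1,2\}$ and put $W'=W\setminus\sigma^{-1}(2)$. Take the principal submatrix of $M$ on $W'$, and replace its diagonal entry at each $v\in B\cap W'$ by $\sigma(v)$. Call the resulting symmetric matrix $M'$, and its diagonal vector $a'$.

Since $y$ vanishes on $B$, equation (3) gives $M'(y|_{W'})=\ell|_{W'}$. By Lemma 4(a), the vector $a'$ also lies in the column space of $M'$. So the system
$$M'x'=a'+\ell|_{W'}$$
has a solution. Extend it by zeros to $x\in\mathbb F_2^W$.

The equations indexed by $R$ say that $x\in X$. The equation indexed by $v\in B\cap W'$ says that
$$(Ax)_v+\sigma(v)x_v=\sigma(v)+\ell_v,$$
that is, $g_{v,\sigma(v)}(x)=0$. If $\sigma(v)=2$, then $g_{v,2}(x)=x_v=0$. This proves (ii), and also that $X\neq\emptyset$.

Now let $x$ be feasible and let $x_v=1$. We must show that $(Ax)_v=\ell_v$. If $v\in R$, then (4) reads $(Ax)_v+a_v=a_v+\ell_v$. If $v\in B$, then $g_{v,2}(x)=1$ and $g_{v,0}(x)=g_{v,1}(x)=(Ax)_v+\ell_v$, and feasibility forces this common value to be $0$. ∎

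The next bound was proved in [6]. We include a short proof in our notation.

**Lemma 7.** $2h_\ell(G)\ge|B|$.

*Proof.* We have $\dim K\ge|W|-|R|=|B|$. By Lemma 4(b), there is $z\in K$ with $|z|\ge|B|$.

For each $v\in B$, the three increments $g_{v,j}(x+z)-g_{v,j}(x)$, $j=0,1,2$, do not depend on $x$. Their sum is $0$, so at least one of them is $0$. Let $\sigma(v)$ be the index of such an increment.

By Lemma 6, the functions $g_{v,\sigma(v)}$ have a common zero $x\in X$. Then $x+z\in X$ is a common zero too. So both $x$ and $x+z$ are $\ell$-admissible, and $|x|+|x+z|\ge|z|\ge|B|$. ∎

Call $v\in W$ **dead** if $x_v=0$ for every $x\in X$. If there were no dead vertices, Lemma 5 applied to the coordinate functions would give $3h_\ell(G)\ge|W|$. The next three lemmas deal with dead vertices.

**Lemma 8.** *If $v$ is dead, there is a vector $p$ supported in $R$ such that $Mp=e_v$ and $p_v=y_v$.*

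*Proof.* Since $X$ is a coset of $K$, the coordinate $v$ vanishes on $K$. So $e_v^{\mathsf T}$ is a linear combination of the rows of $M$ indexed by $R$. As $M$ is symmetric, $e_v=Mp$ for some $p$ supported in $R$.

Take any $x\in X$. By (4), Lemma 4(a) and (3),
$$0=x_v=p^{\mathsf T}Mx=p^{\mathsf T}a+p^{\mathsf T}\ell=p^{\mathsf T}Mp+p^{\mathsf T}My=p_v+y_v .$$
This proves the lemma. ∎

A dead vertex in $B$ causes no loss, because it supplies an extra degree of freedom inside $R$.

**Lemma 9.** *If no vertex of $R$ is dead, then $3h_\ell(G)\ge|R|+|B|$.*

*Proof.* Let $D\subseteq B$ be the set of dead vertices. For each $v\in D$, take a vector $p^{(v)}$ as in Lemma 8. These vectors are linearly independent, since $Mp^{(v)}=e_v$. Let $L$ be their span, and let $C\subseteq R$ be the union of their supports. Then $\dim L=|D|$, the sets $C$ and $D$ are disjoint, and no coordinate in $C$ vanishes identically on $L$.

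Apply Lemma 5 to the coordinate functions $x\mapsto x_w$ for $w\in W\setminus(C\cup D)$. None of them is identically zero on $X$. We obtain a feasible $x$ with at least
$$\frac{|W|-|C|-|D|}{3}$$
ones outside $C\cup D$.

We claim that $x+p$ is feasible for every $p\in L$. The vector $Mp$ is supported in $D$, which is disjoint from $R$, so $x+p\in X$. If $v\in B\setminus D$, then $p_v=0$ and $(Ap)_v=(Mp)_v=0$, so adding $p$ changes none of the values $g_{v,j}(x)$. If $v\in D$, then $g_{v,2}(x+p)=0$ because $v$ is dead. This proves the claim.

By Lemma 4(b), we can choose $p\in L$ so that $x+p$ has at least $(|C|+|D|)/3$ ones in $C$. Outside $C$ it agrees with $x$. Hence $x+p$ is an $\ell$-admissible set of size at least $|W|/3$. ∎

A dead vertex in $R$ allows us to move vertices from $R$ to $B$.

**Lemma 10.** *If some vertex of $R$ is dead, there is a nonempty set $P\subseteq R$ such that at least one of the following holds:*

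(a) $|B(R\setminus P)|\ge|B(R)|+|P|$;

(b) *$P$ is an obstruction for $\ell$ in $G$, and* $|B(R\setminus P)|\ge|B(R)|+|P|-1$.

*Proof.* Let $v\in R$ be dead. Take $p$ from Lemma 8, and let $P\subseteq R$ be its support. Since $p_v=y_v=1$, we have $v\in P$.

The set $R'=R\setminus P$ has indicator vector $y'=y+p$, and $My'=\ell+e_v$. For $w\in(B\cup P)\setminus\{v\}$ we have $y'_w=0$, and therefore
$$d_{R'}(w)\equiv(Ay')_w=(My')_w=\ell_w .$$
So $B(R')$ contains $(B\cup P)\setminus\{v\}$, a set of size $|B|+|P|-1$.

Suppose that some $u\in V\setminus W$ has an odd number of neighbours in $P$. Since $u\notin R\cup B$, we have $d_R(u)\not\equiv\ell(u)$. Hence $d_{R'}(u)\equiv\ell(u)$. So $u$ is a further element of $B(R')$, and (a) holds.

Otherwise every vertex of $V\setminus W$ has an even number of neighbours in $P$. The same is true of each $w\in W\setminus P$, because $p_w=0$ and $w\neq v$ give $(Ap)_w=(Mp)_w=0$. Finally,
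$$\sum_{w\in P}\ell(w)=p^{\mathsf T}\ell=p^{\mathsf T}My=y_v=1 .$$
So $P$ is an obstruction, and (b) holds. ∎

## 4. Proofs of the main results

### Proof of Theorem 3

For $R\subseteq V$, define
$$\Phi(R)=k\,|B(R)|+(k-1)\,|R| .$$
Let $S$ be any $\ell^*$-admissible set, and start with $R=V\setminus S$. For $v\in S$,
$$d_R(v)=\deg_G(v)-d_S(v)\equiv\deg_G(v)+\ell^*(v)\equiv\ell(v)\pmod 2 .$$
Hence $B(R)=S$ and $\Phi(R)=(k-1)n+|S|$.

As long as $R$ contains a dead vertex (with respect to the current set $R$), replace $R$ by $R\setminus P$, where $P$ is given by Lemma 10. In case (a), $\Phi$ increases by at least
$$k|P|-(k-1)|P|=|P|>0 .$$
In case (b), we have $|P|\ge k$ by hypothesis, so $\Phi$ increases by at least
$$k(|P|-1)-(k-1)|P|=|P|-k\ge0 .$$

The set $R$ shrinks at each step, so the process stops after at most $n$ steps. The final set $R$ contains no dead vertex. Lemmas 7 and 9 now give
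$$(k-1)n+|S|\ \le\ \Phi(R)\ =\ |B(R)|+(k-1)\bigl(|R|+|B(R)|\bigr)\ \le\ (3k-1)\,h_\ell(G). \tag{5}$$
Taking $S$ of maximum size proves (1).

For (2), suppose that every vertex outside a set $P$ has an even number of neighbours in $P$. Then
$$\sum_{v\in P}\deg_G(v)=2|E(G[P])|+\sum_{u\notin P}d_P(u)$$
is even. So $\ell$ and $\ell^*$ have the same obstructions, and (1) also holds with $\ell$ and $\ell^*$ interchanged.

Let $\mu=\min\{h_\ell(G),h_{\ell^*}(G)\}$. Applying (1) to whichever labelling attains this minimum gives $(3k-1)\mu\ge(k-1)n+\mu$. This proves (2). ∎

### Proof of Theorem 1

We prove the bound by induction on $n$, for all labellings at once. The case $n=0$ is trivial.

Since $G$ has no isolated vertices, there is no obstruction of size one. If there is none of size two either, Theorem 3 with $k=3$ gives $h_\ell(G)\ge2n/7$.

So suppose that $\{u,u'\}$ is an obstruction. Then $\ell(u)\ne\ell(u')$, and $u,u'$ have the same set $N$ of neighbours in $V\setminus\{u,u'\}$. Let $J$ be the set of isolated vertices of $G-\{u,u'\}$, and put $J_i=\{v\in J:\ell(v)=i\}$ for $i=0,1$. Since $G$ has no isolated vertices, $J\subseteq N$. The graph
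$$H=G-(\{u,u'\}\cup J)$$
has no isolated vertices. Let $n'=n-|J|-2$ be its order. We construct two $\ell$-admissible sets of $G$.

- By induction, $H$ has an $\ell$-admissible set $S_0$ with $|S_0|\ge2n'/7$. Then $S_0\cup J_0$ is $\ell$-admissible in $G$.
- Flip the labels of the vertices of $H$ that lie in $N$. By induction, $H$ has a set $S_1$ with $|S_1|\ge2n'/7$ that is admissible for the new labelling. Exactly one vertex $w\in\{u,u'\}$ satisfies $\ell(w)\equiv|N\cap(S_1\cup J_1)|\pmod 2$. Then $S_1\cup J_1\cup\{w\}$ is $\ell$-admissible in $G$.

Put $t=\max\{|J_0|,\,|J_1|+1\}$. Then $3t\ge|J_0|+2(|J_1|+1)\ge|J|+2$, and so
$$h_\ell(G)\ \ge\ \frac{2n'}{7}+t\ \ge\ \frac{2n'}7+\frac{|J|+2}{3}\ \ge\ \frac{2n}{7}.$$

**The algorithm.** Obstructions of size two are found by checking all pairs. The choice between the two constructions above depends only on $|J_0|$ and $|J_1|$, so only one recursive call is needed. It remains to treat the case in which every obstruction has at least three vertices.

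The proofs in Sections 2 and 3 run in polynomial time. They use Gaussian elimination, the non-branching recursion of Lemma 5, and averaging over an affine space. The averaging is made deterministic by the method of conditional expectations.

So the proof of (5), with $k=3$, turns any $\ell^*$-admissible set $S$ into an $\ell$-admissible set $T$ with $8|T|\ge2n+|S|$ in polynomial time. Equivalently,
$$\frac{2n}7-|T|\ \le\ \frac18\left(\frac{2n}7-|S|\right).$$
The same holds with $\ell$ and $\ell^*$ interchanged.

Start from the empty set and alternate between the two labellings for $j$ rounds, ending with $\ell$, where $j$ is the least integer with $8^j>2n$. The final set $T$ satisfies $2n/7-|T|<1/7$. The left side is an integer multiple of $1/7$, so $|T|\ge2n/7$. ∎

### Proof of Corollary 2

Both lower bounds follow from Theorem 1, using for the first that a graph with all degrees odd has even order.

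For the upper bounds, let $F$ be the complement of the cycle $C_7$. If $F[S]$ has all degrees odd, then $|S|$ is even, so $C_7[S]$ has all degrees even. Since $S$ is a proper subset of the cycle, $C_7[S]$ is a forest, and hence has no edges. So $|S|\le3$, and therefore $|S|\le2$.

As $F$ is connected, it has a connected induced subgraph $F_r$ of order $r$ for each $2\le r\le7$, and $f_{\rm o}(F_r)=2$. Every $n\ge2$ is a sum of $\lceil n/7\rceil$ integers between $2$ and $7$. Since $h_\ell$ is additive over components, the corresponding disjoint union of graphs $F_r$ has $f_{\rm o}=2\lceil n/7\rceil$.

For $f_{\rm oe}$, write $n=7q+r$ with $2\le r\le8$. Take $q$ copies of $F$ with all labels $1$, together with the following labelled graph on $r$ vertices.

| $r$ | Labelled graph | $h_\ell$ |
|---|---|---|
| $2$ | an edge labelled $0,0$ | $1$ |
| $3$ | a path labelled $1,0,0$ in order | $1$ |
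| $4,\dots,7$ | $F_r$ with all labels $1$ | $2$ |
| $8$ | the disjoint union of the examples for $r=2$ and $r=6$ | $3$ |

In every row $h_\ell=\lceil2r/7\rceil$, so the whole graph has $h_\ell=\lceil 2n/7\rceil$. ∎

## 5. Beyond 2/7

Theorem 3 gives a larger constant when small obstructions are absent. For $\ell=\mathbf 1$, every obstruction has odd size. So $f_{\rm o}(G)\ge4n/13$ unless $G$ has an isolated vertex, or a set of three vertices in which every other vertex has zero or two neighbours. Here is another consequence.

**Corollary 11.** *If $G$ contains no 4-cycle and has minimum degree $\delta\ge1$, then*
$$f_{\rm oe}(G)\ge\frac{\delta}{3\delta+2}\,n .$$

*Proof.* Let $P$ be an obstruction for any labelling, and let $v\in P$. The vertex $v$ has at most $|P|-1$ neighbours in $P$. Each neighbour of $v$ outside $P$ has a neighbour in $P\setminus\{v\}$, and no two of them share such a neighbour, since there is no 4-cycle. Hence $\delta\le2(|P|-1)$. Apply (2) with $k=\lceil\delta/2\rceil+1$. ∎

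We do not know whether every connected graph other than $K_1$ and the complement of $C_7$ satisfies $f_{\rm o}(G)\ge n/3$. The complement of $C_7$ has chromatic number four, so a positive answer would settle the remaining case $\chi=3$ of Scott's conjecture.
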